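\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,enumitem}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathsf E}
\newcommand{\Prob}{\mathsf P}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Ent}{\operatorname{H}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Small deviations of log-concave processes]{Majorizing measures and small deviations\\ of log-concave processes}
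\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a centered log-concave random vector and let $X_t=\ip tX$, $t\in T$. We determine every quantile of $\sup_t|X_t|$ below the median, up to a universal factor. The $\delta$-quantile is comparable to the least expected supremum over a section of the absolutely convex hull of $T$ by an $L^p$ ball, whose radius must allow the $L^p$-centroid body to be covered by $1/\delta$ balls. No independence, symmetry or growth condition is assumed, and there is no loss in the level $\delta$.

For unconditional $X$ we also remove the covering numbers. Up to universal constants, the logarithm of the small ball probability is an explicit integral of the $L^2$ modulus of continuity of the process on that convex hull. The majorizing measures which describe the expected supremum therefore describe its whole lower tail. As applications we extend the Kuelbs--Li--Linde theorem to all log-concave laws and find the order of their quantization error in every norm. The proofs rest on Anderson's inequality for two independent copies given their sum, an absorption argument, and hypercontractive smoothing.
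\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a centered random vector in $\R^n$ whose law $\mu$ has a log-concave density. A bounded set $T\subset\R^n$, $T\not\subset\{0\}$, indexes the process $X_t=\ip tX$. Put
\[
 \norm x_T=\sup_{t\in T}|\ip tx|,\qquad S(T)=\E\norm X_T .
\]
Every nonzero seminorm has this form, so norms of random series and of random matrices are included. We want to read the distribution of $\norm X_T$ from the geometry of $T$, with constants that do not depend on $n$, $T$ or $\mu$.

Much is known about the mean. The Gaussian case is the majorizing measure theorem of Fernique and Talagrand \cite{Tal}, and random signs were treated by Bednorz and Lata\l a \cite{BL}. Hu, Wang and Wu \cite{HWW} found one majorizing measure formula for all independent symmetric coordinates with log-concave tails, and Bednorz \cite{Bed} obtained such a formula for unconditional log-concave vectors. Above the mean, Zhang \cite{Zh} showed that the moments of $\norm X_T$ are determined by $S(T)$ and the moments of the individual $X_t$.

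This leaves the lower half of the distribution, that is, the small ball problem. Write
\[
 \phi(r)=-\log\Prob(\norm X_T\le r),\qquad
 Q_\delta=\inf\{r>0:\Prob(\norm X_T\le r)\ge\delta\}.
\]
The number $S(T)$ says little about these functions. For a standard Gaussian vector, the sets $\{e_1\}$ and $n^{-1/2}B_2^n$ both have $S(T)\asymp1$. For small $r$, however, $\phi(r)$ has order $\log(1/r)$ for the first and $n\log(1/r)$ for the second.

We show that expected suprema do determine the lower tail, provided that they are taken over suitable parts of the convex hull of $T$.

The letters $c,C,C_0,C_1,\dots$ stand for positive universal constants, and the numbered ones keep their values. We write $a\asymp b$ if $cb\le a\le Cb$. The unit ball of $\ell_q^n$ is $B_q^n$, and $|\cdot|$ is the Euclidean norm. The least number of translates of $B$ that cover $A$ is $N(A,B)$.

\subsection{The main theorems}

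Let $K_T=\{x:\norm x_T\le1\}$. Its polar $\widehat T$ is the closed convex hull of $T\cup(-T)$. For $p\ge1$ put
\[
 \rho_p(t)=(\E|X_t|^p)^{1/p},\qquad
 T_{p,r}=\{t\in\widehat T:\rho_p(t)\le r\}.
\]
The centroid body $Z_p$ is the convex body with support function $\rho_p$. Define
\begin{equation}\label{eq:G}
 \cG_\delta(T)=\inf\bigl\{S(T_{p,r}):\ p\ge1,\ r>0,\ N(Z_p,rK_T)\le1/\delta\bigr\}.
\end{equation}

\begin{theorem}\label{thm:quantile}
For every centered log-concave $X$, every $T$ and every $0<\delta\le1/2$,
\[
 Q_\delta\asymp\cG_\delta(T).
\]
\end{theorem}

The same $\delta$ appears on both sides. This matters, since for small $\delta$ the quantiles $Q_\delta$ and $Q_{\delta^2}$ have different orders.

The second theorem uses the index set alone. Consider the modulus of continuity
\[
 w(\sigma)=S(T_{2,\sigma})
 =\E\sup\{X_t:t\in\widehat T,\ \E X_t^2\le\sigma^2\},
\]
and set
\begin{equation}\label{eq:kappa}
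 \kappa(r)=\inf\{d>0:w(r/\sqrt d)\le r\},\qquad
 \Phi(r)=\int_r^\infty\kappa(u)\,\frac{du}u .
\end{equation}
Thus $\kappa(r)=0$ for $r\ge S(T)$, while $\kappa(r)=(w(\sigma)/\sigma)^2$ if $r=w(\sigma)<S(T)$. One may regard $\kappa(r)$ as the number of degrees of freedom of the process at resolution $r$. Recall that $X$ is unconditional if its law is invariant under all sign changes of the coordinates.

\begin{theorem}\label{thm:modulus}
If $X$ is unconditional and log-concave, then for every $T$ and $0<r\le S(T)$,
\begin{equation}\label{eq:modulus}
 c\,\Phi(Cr)\le-\log\Prob\Bigl(\sup_{t\in T}|X_t|\le r\Bigr)\le C\,\Phi(cr).
\end{equation}
\end{theorem}

The coordinates may be bounded and their tails may steepen at any rate. No regularity of $w$ or $\phi$ is required. Corollary~\ref{cor:nonsym} extends the result to independent coordinates without symmetry. We do not prove \eqref{eq:modulus} for all log-concave vectors. In that generality its left inequality, already for $T=B_2^n$, would contain the slicing theorem; see \cite{DP}. A density is needed in both theorems, since a single random sign has $\phi(r)=\infty$ for $r<1$.

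\subsection{Gaussian, product and unconditional processes}

For a finite set $F\subset\R^n$ and costs $D_u$, $u>0$, let
\[
 \cM(F)=\inf_m\max_{t\in F}\int_0^\infty
 -\log\sum_{s\in F}m(s)e^{-D_u(t,s)}\,du,
\]
where $m$ runs over the probability measures on $F$. For an infinite set take the supremum over its finite subsets. It is known that $\E\max_{t\in F}X_t\asymp\cM(F)$ in the following two cases.
\begin{enumerate}[label=(\alph*)]
\item The coordinates are independent, symmetric and normalized as in \cite{HWW}, and $D_u(t,s)=\sum_i\Psi_i(|t_i-s_i|/u)$, where $\Psi_i$ is the cost built there from the $i$th tail \cite[Theorem~1.1]{HWW}.
\item The vector is unconditional, and $D_u(t,s)=\KL(\mu_{(t-s)/u}\Vert\mu)$. Here $\mu_h$ is the probability proportional to $e^{\ip hx}\mu(dx)$, and the cost is infinite if it does not exist \cite[Corollary~1.2]{Bed}.
\end{enumerate}

\begin{corollary}\label{cor:mm}
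In cases \textup{(a)} and \textup{(b)}, both theorems hold with $\cM(T_{p,r})$ in place of $S(T_{p,r})$ in the definitions of $\cG_\delta$ and $w$. For a standard Gaussian vector one may use Talagrand's $\gamma_2(T_{p,r})$.
\end{corollary}

This is a deterministic description of all small ball probabilities of these processes. We are not aware of an earlier appearance of \eqref{eq:modulus} even in the Gaussian case.

\subsection{Earlier results and proof strategy}

For Gaussian measures, Kuelbs and Li \cite{KL} related $\phi$ to the covering numbers of the Cameron--Martin ball. Li and Linde \cite{LL} completed the equivalence for regularly varying rates, and the link with quantization was made in \cite{DFMS,GLP}. These arguments use the Cameron--Martin formula and Gaussian isoperimetry. Theorem~\ref{thm:quantile} is in this tradition, with $Z_p$ in the role of the dilated Cameron--Martin ball. For log-concave measures, one-sided small ball bounds were proved by Lata\l a \cite{Lat} and Paouris \cite{Pao}, among others. The recent convex-order comparison \cite{CO} concerns expectations of convex functions of log-concave vectors and is not used here. Local widths such as $w(\sigma)$ are familiar in convex geometry and statistics. Mourtada \cite{Mou} combined them with covering numbers to characterize the Wills functional.

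Our proofs are organized around the doubling exponent
\[
 d=\log\frac{\mu(MK)}{\mu(K)}
\]
of a symmetric convex set $K$, where $M$ is a large constant. For symmetric $X$ there are three steps.

First, given the sum of two independent copies of $X$, their difference is symmetric and log-concave. Anderson's inequality for this conditional law replaces the Cameron--Martin formula and gives
\[
 N(Z_p,32K)\le e^{C_0p}/\mu(K).
\]
For $\mu(K)=1/2$ this is the generalized dual Sudakov inequality proposed in \cite{MMP}. We need it for arbitrarily small sets, with exponent one on $\mu(K)$.

Second, a typical value of $X$ lies in $C(K+Z_d)$. The interpolation argument of Zhang \cite{Zh} gives such a statement with $\log(1/\mu(K))$, which can be far larger, in place of $d$. We lower the index to $d$ by making $X$ collide with a small multiple of an independent copy and absorbing the error. An absorption of a different kind is central in \cite{HWW}.

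Third, for unconditional $X$ we show that $Z_d$ may be replaced by $\sqrt dB_2^n$, and that the resulting statement has a converse. For both purposes we apply a hypercontractive Markov operator which multiplies linear functions by $1/3$. It preserves a decomposition of $X$ into a point of $K$ and a remainder, and it makes large coordinates of the remainder rare enough to be encoded cheaply. Ornstein--Uhlenbeck smoothing was used for Gaussian lower deviations in \cite{PTV}.

Section~\ref{sec:copies} contains the inequalities for two copies, and Section~\ref{sec:local} the localization. The main theorems are proved in Section~\ref{sec:formulas}. Section~\ref{sec:apps} gives consequences and an example.

\section*{Tool and computational resource disclosure}
This paper was written by an AI system. No proof relies on numerical computation.

\section{Inequalities for two independent copies}\label{sec:copies}

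This section proves the covering bound and the collision inequality. We first list the classical facts that we use.

\subsection{Preliminaries}

A \emph{body} is a closed symmetric convex set with the origin in its interior. It may be unbounded. We write $\norm\cdot_K$ for its gauge, $h_K$ for its support function and $K^\circ$ for its polar. For (F1), (F2) and (F4) see \cite[Chapters~1 and~2]{BGVV}.

\begin{enumerate}[label=(F\arabic*)]
\item (Pr\'ekopa, Anderson.) For convex $A$, the function $y\mapsto\mu(y+A)$ is log-concave. If $\mu$ is symmetric, then $\mu(A)\le\mu(\frac12(A-A))$, and for a body $K$ the function $s\mapsto\mu(sy+K)$ is nonincreasing on $[0,\infty)$.
\item (Borell.) For every seminorm and $q\ge p\ge1$,
\[
 (\E\norm X^q)^{1/q}\le C\tfrac qp(\E\norm X^p)^{1/p}.
\]
In particular $Z_q\subset C\frac qpZ_p$. If $\mu(K)\ge3/4$, then $\E\norm X_K\le C$.
\item (Lata\l a \cite{Lat}.) If $K$ is a body and $\mu(K)\le3/4$, then $\mu(sK)\le Cs\mu(K)$ for $0<s\le1$. Hence $\mu(CaK)\ge\min\{3/4,a\mu(K)\}$ for every body $K$ and every $a\ge1$.
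\item (Gr\"unbaum.) A closed convex set of measure at least $3/4$ contains the barycenter of $\mu$.
\item (\cite{Hit,BN}.) If $X$ is unconditional and $\E X_i^2=1$ for all $i$, then
\[
 C_2^{-1}(\sqrt pB_2^n\cap B_\infty^n)\subset Z_p\subset C_2(\sqrt pB_2^n+pB_1^n),\qquad p\ge1.
\]
\end{enumerate}
A vector as in (F5) will be called \emph{normalized unconditional}. For symmetric $X$, (F2) and the Paley--Zygmund inequality give a constant $C_0\ge1$ with
\begin{equation}\label{eq:PZ}
 \Prob\bigl(X_t\ge\tfrac12\rho_p(t)\bigr)\ge e^{-C_0p},\qquad p\ge1.
\end{equation}
Finally, the polar of $K_T+r^{-1}Z_p$ is $\{t:h_{K_T}(t)+\rho_p(t)/r\le1\}$. This set lies between $\frac12T_{p,r}$ and $T_{p,r}$, so
\begin{equation}\label{eq:polar}
 r\,\E\norm X_{rK_T+Z_p}\le S(T_{p,r})\le2r\,\E\norm X_{rK_T+Z_p}.
\end{equation}

\subsection{Shifted balls}

Let $X'$ be an independent copy of $X$, and put
\[
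 U=\frac{X+X'}2,\qquad V=\frac{X-X'}2.
\]
If $f$ is the density of $X$, then given $U=u$ the vector $V$ has density proportional to $f(u+v)f(u-v)$. This density is even and log-concave, whether or not $f$ is even.

\begin{lemma}\label{lem:swap}
For every body $K$, every $x\in\R^n$ and every Borel set $H$,
\[
 \Prob(U\in H,\ V\in K)\ge\Prob(U\in H,\ X'\in x+K).
\]
In particular, $\Prob(X-X'\in2K)\ge\sup_x\mu(x+K)$.
\end{lemma}

\begin{proof}
Given $U=u$, the event $X'\in x+K$ is the event $V\in u-x+K$. By (F1) its conditional probability is at most that of $V\in K$. Integrate over $u\in H$.
\end{proof}

\begin{proposition}\label{prop:cover}
Let $X$ be symmetric, let $K$ be a body and let $p\ge1$. Then
\begin{equation}\label{eq:shift}
 \mu(y+4K)\ge e^{-C_0p}\mu(K)\qquad\text{for all }y\in\tfrac14Z_p,
\end{equation}
and
\begin{equation}\label{eq:cover}
 N(Z_p,32K)\le e^{C_0p}/\mu(K).
\end{equation}
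\end{proposition}

\begin{proof}
Put $g(y)=\mu(y+2K)$ and $\alpha=e^{-C_0p}\mu(K)$. The set $L=\{g\ge\alpha\}$ is convex by (F1), and it contains $0$. Fix $t\ne0$ with $h=h_K(t)<\infty$, and write $\rho=\rho_p(t)$. Let
\[
 H=\{u:\ip tu\ge\rho/4-h/2\}.
\]
If $X_t\ge\rho/2$ and $X'\in K$, then $U\in H$. Independence, \eqref{eq:PZ} and Lemma~\ref{lem:swap} therefore give
\[
 \Prob(U\in H,\ V\in K)\ge\alpha.
\]
On this event $X_t\ge\rho/4-3h/2$ and $X'\in X+2K$. Hence
\[
 \E\bigl[g(X)\ind_{\{X_t\ge\rho/4-3h/2\}}\bigr]\ge\alpha,
\]
so $L$ meets the half-space $\{y:\ip ty\ge\rho/4-3h/2\}$.

We have shown that $\frac14\rho_p(t)\le h_L(t)+\frac32h_K(t)$. This is also true when $h_K(t)=\infty$. Thus $\frac14Z_p$ lies in the closure of $L+\frac32K$, and so in $L+2K$. If $y\in l+2K$ with $l\in L$, then $y+4K\supset l+2K$. This proves \eqref{eq:shift}.

Now take a maximal set of points $y_j\in\frac14Z_p$ whose differences lie outside $8K$. The sets $y_j+4K$ are disjoint, so there are at most $1/\alpha$ of them. By maximality the sets $y_j+8K$ cover $\frac14Z_p$.
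\end{proof}

\subsection{A collision inequality}

The first part of the next lemma is Proschan's peakedness inequality in the form of Olkin and Tong \cite{OT}. The second adapts an argument of Schechtman, Schlumprecht and Zinn \cite{SSZ} for Gaussian measure.

\begin{lemma}\label{lem:two}
Let $X$ be symmetric and let $K,L$ be bodies. Then
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Prob(X+sX'\in2K)\ge\mu(K)$ for $0\le s\le1$;
\item $\mu(2(K\cap L))\ge\mu(K)\mu(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $X+sX'=(1+s)(U+aV)$ with $a=(1-s)/(1+s)\in[0,1]$. Since $X$ is symmetric, the law of $U$ given $V$ is also symmetric and log-concave. By (F1),
\[
 \Prob(U+aV\in K)\ge\Prob(U+V\in K)=\mu(K).
\]

(ii) Given $U=u$, the event $\{X\in K,X'\in L\}$ says that $V$ lies in the convex set $A_u=(K-u)\cap(u-L)$. Since $\frac12(A_u-A_u)\subset K\cap L$, two applications of (F1) give
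\[
 \mu(K)\mu(L)\le\Prob(V\in K\cap L)=\E\,\mu\bigl(X'+2(K\cap L)\bigr)\le\mu(2(K\cap L)).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:collision}
Let $X$ be symmetric, let $K,L$ be bodies and let $M\ge4$. Then
\[
 \mu\Bigl(4K+\frac8ML\Bigr)\ge\mu(L)\,\frac{\mu(K)}{\mu(MK)}.
\]
\end{proposition}

\begin{proof}
Put $s=4/M$. Apply Lemma~\ref{lem:two}(ii) in $\R^{2n}$ to the vector $(X,X')$ and the bodies $\{x+sx'\in2K\}$ and $\{x'\in L\}$. Together with part (i), this gives
\[
 \Prob(X+sX'\in4K,\ X'\in2L)\ge\mu(K)\mu(L).
\]
On this event $X\in4K+2sL$ and $X'\in-X/s+MK$. Given $X$, the second condition has probability at most $\mu(MK)$, by (F1). The left side is therefore at most $\mu(4K+2sL)\mu(MK)$.
\end{proof}

\section{From doubling to localization}\label{sec:local}

In this section $X$ is symmetric. Our goal is Theorem~\ref{thm:local}, which places a typical value of $X$ near a body of bounded doubling exponent, however small its measure is. We first treat bodies of measure at least $e^{-2d}$ and then use Proposition~\ref{prop:collision}.

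\subsection{Conditioning and prescribed index laws}

We write $I(\cdot\,;\cdot)$ for mutual information and $\Ent$ for entropy. Inequality \eqref{eq:zhang} below is a case of Zhang's comparison of information budgets \cite[Proposition~2.2]{Zh}. We repeat his proof, since he assumes compact support.

\begin{lemma}\label{lem:condition}
Let $A$ be a body with $\mu(A)\ge e^{-2d}$, where $d\ge1$. Let $t_1,\dots,t_m\in A^\circ$, and let $J$ be a random index, defined jointly with $X$, with $\Prob(J=j)=\pi_j>0$. There are vectors $y_j$ and numbers $h_j\ge0$ such that
\begin{gather}
 \E\ip{t_J}X\le3+\sum_j\pi_j\ip{t_j}{y_j},\label{eq:c1}\\
 y_j\in CZ_{1+h_j},\qquad\sum_j\pi_jh_j\le4d,\label{eq:c2}\\
 \sum_j\pi_j\ip t{y_j}^2\le\rho_2(t)^2\quad\text{for all }t.\label{eq:c3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\nu=\mu(\,\cdot\mid A)$ and $D=2d$, so that $\KL(\nu\Vert\mu)\le D$. For $\xi\in\{\mu,\nu\}$ put
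\[
 R_\xi(h)=\sup\{\E\ip{t_L}Y:\ Y\sim\xi,\ L\sim\pi,\ I(L;Y)\le h\}.
\]
These functions are constant for $h\ge\Ent(\pi)$. Moreover $0\le R_\nu\le1$, because $\nu$ is centered and is carried by $A$. We claim that
\begin{equation}\label{eq:zhang}
 R_\mu(h+3D)-R_\mu(h+2D)\le R_\nu(h+2D)-R_\nu(h),\qquad h\ge0.
\end{equation}

Take couplings $(L,Y_0)$ and $(L,Y_1)$ that are admissible for $R_\mu(h+3D)$ and $R_\nu(h)$. Given $L$, couple $Y_0$ and $Y_1$ by quadratic optimal transport, and put $Y=(Y_0+Y_1)/2$. The conditional laws of $Y_0$ and $Y_1$ have bounded densities with respect to $\mu$. Relative entropy with respect to a log-concave measure is displacement convex \cite{McC}. For each of the three vectors we have the chain rule
\[
 \sum_j\pi_j\KL(\Law(Y\mid L=j)\Vert\mu)=I(L;Y)+\KL(\Law(Y)\Vert\mu).
\]
It follows that $I(L;Y)\le\frac12(h+3D)+\frac12(h+D)=h+2D$.

Draw $L'$ from the law of $L$ given $Y$, conditionally independently of $(Y_0,Y_1)$. Then $(L',Y)$ has the law of $(L,Y)$, and data processing gives $I(L';Y_i)\le h+2D$ for $i=0,1$. Thus
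\[
 \E\ip{t_L}{Y_0+Y_1}=\E\ip{t_{L'}}{Y_0+Y_1}\le R_\mu(h+2D)+R_\nu(h+2D),
\]
which proves \eqref{eq:zhang}. Summing over $h=0,D,2D,\dots$ yields $R_\mu(\infty)\le R_\mu(2D)+2$.

Choose a coupling $(L,X)$ with $I(L;X)\le2D$ whose value is within $1$ of $R_\mu(2D)$. Put
\[
 y_j=\E[X\mid L=j],\qquad h_j=\KL(\Law(X\mid L=j)\Vert\mu).
\]
Then \eqref{eq:c1} holds, $\sum_j\pi_jh_j=I(L;X)\le4d$, and \eqref{eq:c3} is Jensen's inequality.

It remains to locate $y_j$. Let $q=1+h_j$ and $\rho_q(t)=1$. Then $\rho_k(t)\le1$ for $k\le q$, and $\rho_k(t)\le Ck/q$ for $k>q$. Expanding the exponential, we get $\E e^{cq|X_t|}\le e^{cq}+1$ for a small universal $c$. The variational inequality for relative entropy gives $cq\ip t{y_j}\le h_j+cq+\log2$. Hence $\ip t{y_j}\le C$, that is, $y_j\in CZ_q$.
\end{proof}

\subsection{A smoothing operator}

\begin{lemma}\label{lem:smooth}
Let $X$ be centered and log-concave with identity covariance. There is an exchangeable pair $(X,X^*)$ such that the operator $\Pi g(X)=\E[g(X^*)\mid X]$ satisfies
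\[
 \Pi\ell=\ell/3\ \text{ for linear }\ell,\qquad
 \norm{\Pi g}_4\le\norm g_2,\qquad\norm{\Pi g}_2\le\norm g_{4/3}.
\]
The norms are those of $L^q(\mu)$.
\end{lemma}

\begin{proof}
Suppose first that $-\log f$ is smooth and that its Hessian lies between two positive multiples of the identity. By the moment measure theorem \cite{CEK}, $\mu$ is the image of a probability $e^{-\psi}dz$ under $\nabla\psi$, with $\psi$ convex. We use the following facts, which are collected in \cite[Sections~2 and~3]{Mil}. The function $\psi$ is smooth, $\nabla\psi$ is a diffeomorphism, and $\nabla^2\psi$ is bounded above and below by positive constants. The complete weighted manifold $(\R^n,\nabla^2\psi,e^{-\psi}dz)$ has Bakry--\'Emery curvature at least $1/2$, a theorem of Kolesnikov \cite{Kol}. Its nonnegative weighted Laplacian $\mathcal L$ satisfies $\mathcal L\,\partial_i\psi=\partial_i\psi$.

By the theorems of Bakry--\'Emery and Gross \cite[Chapter~5]{BGL}, $e^{-s\mathcal L}$ is a contraction from $L^2$ to $L^{1+e^s}$. Take $s=\log3$. Let $(X,X^*)$ be the image under $\nabla\psi$ of the stationary diffusion at times $0$ and $s$. This pair is exchangeable, and for bounded continuous $g_1,g_2$,
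\begin{equation}\label{eq:pair}
 \E\bigl[(X^*-X/3)g_1(X)\bigr]=0,\qquad
 \E g_1(X)g_2(X^*)\le\norm{g_1}_{4/3}\norm{g_2}_2 .
\end{equation}

A general $\mu$ is a weak limit of such measures: convolve with a small Gaussian, multiply by a nearly constant Gaussian factor, and normalize. The corresponding pairs are tight and have bounded second moments, so any limit pair satisfies \eqref{eq:pair}. The three assertions follow by density and exchangeability.
\end{proof}

We apply $\Pi$ to vector fields coordinate by coordinate. It is self-adjoint, and it preserves every closed convex set of values.

For the rest of the section, $W_d$ denotes $Z_d$. If $X$ is normalized unconditional, $W_d$ may instead denote $\sqrt dB_2^n$.

\begin{proposition}\label{prop:large}
If $A$ is a body with $\mu(A)\ge e^{-2d}$ and $d\ge1$, then $\E\norm X_{A+W_d}\le C_1$.
\end{proposition}

\begin{proof}
The compact set $\Theta=(A+W_d)^\circ$ is contained in $A^\circ\cap W_d^\circ$. It suffices to bound $\E\ip{\theta(X)}X$ for every measurable $\theta$ with finitely many values in $\Theta$.

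Let $W_d=Z_d$. Apply Lemma~\ref{lem:condition} with $t_J=\theta(X)$. Since $\rho_d(t_j)\le1$, (F2) and \eqref{eq:c2} give $\ip{t_j}{y_j}\le C(1+h_j/d)$. The right side of \eqref{eq:c1} is thus at most $C$.

Now let $W_d=\sqrt dB_2^n$, so that $|\theta|\le d^{-1/2}$. The field $\bar\theta=\Pi\theta$ takes values in $\Theta$, and
\[
 \E\ip{\bar\theta(X)}X=\tfrac13\E\ip{\theta(X)}X.
\]
Partition $\Theta$ into finitely many sets of diameter at most $1/\E|X|$. Let $J=J(X)$ label the set containing $\bar\theta(X)$, and put $t_j=\E[\bar\theta(X)\mid J=j]\in\Theta$. Apply Lemma~\ref{lem:condition}, and define the field $y(x)=y_{J(x)}$. Then
\begin{equation}\label{eq:transfer}
 \tfrac13\E\ip\theta X\le4+\E\ip{\bar\theta}y
 =4+\E\ip\theta{\Pi y}\le4+\bigl(\E|\Pi y|^2/d\bigr)^{1/2}.
\end{equation}

Write $y^i$ for the coordinates of $y$. By \eqref{eq:c3}, $\norm{y^i}_2\le1$. For real $a,b$ we have $\min\{|a+b|,|a+b|^2\}\le4a^2+2|b|$. Hence \eqref{eq:c2} and (F5) give
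\[
 \sum_i\E\min\{|y^i|,|y^i|^2\}\le C\sum_j\pi_j(1+h_j)\le Cd.
\]
Split $y^i=u_i+v_i$, where $u_i=y^i\ind_{\{|y^i|\le1\}}$. Then $\norm{\Pi u_i}_2^2\le\E u_i^2$. By Lemma~\ref{lem:smooth} and H\"older's inequality,
\[
 \norm{\Pi v_i}_2^2\le\norm{v_i}_{4/3}^2\le\norm{v_i}_1\norm{v_i}_2\le\E|v_i|.
\]
So $\E|\Pi y|^2\le2\sum_i(\E u_i^2+\E|v_i|)\le Cd$, and \eqref{eq:transfer} completes the proof.
\end{proof}

\subsection{The localization theorem}

\begin{theorem}\label{thm:local}
There is a universal $M$ with the following property. Let $K$ be a body with $\mu(MK)\le3/4$, and put $d=\log(\mu(MK)/\mu(K))$. Then $d\ge C_0$ and
\[
 \E\norm X_{K+W_d}\le10C_1.
\]
\end{theorem}

\begin{proof}
By (F3), $d\ge\log(M/C)$. Fix $M\ge\max\{4,32C_1\}$ so large that this is at least $C_0$. Let $m=\E\norm X_{K+W_d}$, which is finite and positive. The body $L=2m(K+W_d)$ has measure at least $1/2$. By Proposition~\ref{prop:collision}, the body $A=4K+(8/M)L$ satisfies
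\[
 \mu(A)\ge\tfrac12e^{-d}\ge e^{-2d}.
\]
Moreover $A+W_d\subset(5+16m/M)(K+W_d)$. Proposition~\ref{prop:large} now gives
\[
 m\le\Bigl(5+\frac{16m}M\Bigr)\E\norm X_{A+W_d}\le5C_1+\frac m2.\qedhere
\]
\end{proof}

\section{The two small ball formulas}\label{sec:formulas}

We now prove the main theorems. The first needs a way to return to the origin without symmetry. The second needs a converse to Theorem~\ref{thm:local}.

\subsection{The quantile formula}

Here $X$ is centered but need not be symmetric.

\begin{lemma}\label{lem:center}
Let $0<\delta\le1/2$. If a union of at most $1/\delta$ translates of a body $K$ has measure at least $7/8$, then $\mu(CK)\ge\delta$.
\end{lemma}

\begin{proof}
The translates of measure less than $\delta/8$ have total measure at most $1/8$. If $y$ belongs to any other translate, then $y+2K$ contains that translate. So the closed convex set $\{y:\mu(y+2K)\ge\delta/8\}$ has measure at least $3/4$. By (F4) it contains $0$. Thus $\mu(2K)\ge\delta/8$, and (F3) applies with $a=8$.
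\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantile}]
Let $(p,r)$ be admissible in \eqref{eq:G}. Put $s=S(T_{p,r})$ and $B=s(K_T+r^{-1}Z_p)$. By \eqref{eq:polar} and admissibility,
\begin{equation}\label{eq:B}
 \E\norm X_B\le1,\qquad N(B,2sK_T)\le1/\delta.
\end{equation}
Since $\mu(8B)\ge7/8$, Lemma~\ref{lem:center} gives $Q_\delta\le Cs$. Hence $Q_\delta\le C\cG_\delta(T)$.

For the converse we prove a little more:
\begin{equation}\label{eq:anycenter}
 \sup_x\mu(x+aK_T)\ge\delta\quad\Longrightarrow\quad\cG_\delta(T)\le Ca.
\end{equation}
The choice $a=Q_\delta$ then finishes the proof. Let $Y=X-X'$, with law $\tilde\mu$ and centroid bodies $\widetilde Z_p$. This vector is symmetric and log-concave. Since $X$ is centered,
\[
 Z_p\subset\widetilde Z_p\subset2Z_p,\qquad\E\norm X\le\E\norm Y
\]
for every seminorm. Put $K=2aK_T$. By Lemma~\ref{lem:swap}, $\tilde\mu(K)\ge\delta$.

If $\tilde\mu(MK)>3/4$, then $S(T)\le Ca$ by (F2). This suffices, because $\cG_\delta(T)\le S(T)$, as one sees by taking $r$ large.

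Otherwise apply Theorem~\ref{thm:local} to $Y$, with $d=\log(\tilde\mu(MK)/\tilde\mu(K))$. Put
\[
 p=d/C_0\ge1,\qquad r=64Ma.
\]
Use \eqref{eq:cover} for the larger body $MK$. The gain in measure pays exactly for the factor $e^{C_0p}$:
\[
 N(Z_p,rK_T)\le N(\widetilde Z_p,32MK)\le\frac{e^d}{\tilde\mu(MK)}=\frac1{\tilde\mu(K)}\le\frac1\delta.
\]
So $(p,r)$ is admissible. By (F2), $K+\widetilde Z_d\subset C(rK_T+Z_p)$. Therefore \eqref{eq:polar} and Theorem~\ref{thm:local} give
\[
 S(T_{p,r})\le Cr\,\E\norm Y_{K+\widetilde Z_d}\le Ca.\qedhere
\]
\end{proof}

\subsection{From localization to doubling}

Suppose that $X$ typically lies in $K+\sqrt dB_2^n$. We would like to cover the Euclidean ball by means of Proposition~\ref{prop:cover}, but for bounded coordinates that ball need not lie in any $CZ_p$. We therefore smooth the remainder and encode its large coordinates separately.

\begin{proposition}\label{prop:converse}
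Let $X$ be normalized unconditional, let $K$ be a body and let $d\ge1$. If $\E\norm X_{K+\sqrt dB_2^n}\le1$, then
\[
 \mu(54K)\le e^{Cd}\mu(27K).
\]
\end{proposition}

\begin{proof}
Put $\lambda(x)=\norm x_{K+\sqrt dB_2^n}$. Let $k(x)$ be the point of $\{\norm\cdot_K\le\lambda(x)\}$ nearest to $x$, and let $z(x)=x-k(x)$. Then $|z(x)|\le\lambda(x)\sqrt d$. By (F2), the numbers $v_i=\E z_i(X)^2$ satisfy $\sum_iv_i\le C_3d$, with $C_3\ge1$. Apply the operator of Lemma~\ref{lem:smooth} and put $\zeta=\Pi z(X)$. We obtain
\begin{equation}\label{eq:split}
 X/3=\Pi k(X)+\zeta,\qquad\E\norm{\Pi k(X)}_K\le1,\qquad
 \E\zeta_i^2\le v_i,\qquad\E\zeta_i^4\le v_i^2.
\end{equation}

Fix $\eps=\min\{1,(1728C_2)^{-1}\}$. Round each coordinate of $\zeta$ toward zero on the grid $\eps\mathbb Z$. Thus
\[
 \zeta=\eps m+b,\qquad m\in\mathbb Z^n,\qquad|b_i|\le\min\{\eps,|\zeta_i|\}.
\]
Since $m_i$ is an integer,
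\[
 \alpha_i:=\E|m_i|\le\E m_i^4\le v_i^2/\eps^4.
\]
The geometric law maximizes entropy on the nonnegative integers for a given mean. As $\log(1+x)\le\sqrt x$, we get
\[
 \Ent(|m_i|)\le\log(1+\alpha_i)+\alpha_i\log(1+1/\alpha_i)\le2\sqrt{\alpha_i}.
\]
The sign adds at most $\Prob(m_i\ne0)\le\sqrt{\alpha_i}$. Hence
\[
 \Ent(m)\le3\sum_i\sqrt{\alpha_i}\le3C_3d/\eps^2.
\]
This is the step that needs the fourth moment bound in \eqref{eq:split}.

Put $p=24C_3d/\eps^2$. Let $F$ be the set of values that $m$ takes with probability at least $e^{-p}$, so that $|F|\le e^p$. By Markov's inequality, each of the events
\[
 m\in F,\qquad\norm{\Pi k(X)}_K\le8,\qquad|b|\le\eps\sqrt p
\]
has probability at least $7/8$. On the last one, (F5) gives
\[
 b\in\eps(\sqrt pB_2^n\cap B_\infty^n)\subset Z_p/1728.
\]
Since $1728=32\cdot54$, the bound \eqref{eq:cover} for the body $54K$ covers this set by $e^{C_0p}/\mu(54K)$ translates of $K$.

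Thus, with probability at least $1/2$, the vector $X/3$ lies in a fixed union of at most $e^{(1+C_0)p}/\mu(54K)$ translates of $9K$. By (F1), every translate of $27K$ has measure at most $\mu(27K)$. Therefore
\[
 \frac12\le e^{(1+C_0)p}\,\frac{\mu(27K)}{\mu(54K)}.\qedhere
\]
\end{proof}

\subsection{The modulus formula}

\begin{proof}[Proof of Theorem~\ref{thm:modulus}]
Rescale the coordinates of $X$, and those of $T$ inversely. We may then assume that $X$ is normalized, so that $Z_2=B_2^n$. In this case \eqref{eq:polar} reads
\begin{equation}\label{eq:polar2}
 u\,\E\norm X_{uK_T+\sqrt dB_2^n}\le w(u/\sqrt d)\le2u\,\E\norm X_{uK_T+\sqrt dB_2^n}.
\end{equation}
Convexity of $\widehat T$ gives $w(a\sigma)\le aw(\sigma)$ for $a\ge1$, so $\kappa$ is nonincreasing. Also
\begin{equation}\label{eq:kmin}
 \kappa(u)\ge c\qquad\text{for }u<S(T).
\end{equation}
Indeed, if $w(u/\sqrt d)\le u<S(T)$, then $\widehat T$ contains a point of length $u/\sqrt d$. By (F2), $u\ge w(u/\sqrt d)\ge cu/\sqrt d$.

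\emph{The left inequality.} Let $u>0$. If $\mu(MuK_T)>3/4$, then $S(T)\le Cu$, so $\kappa(Cu)=0$. Otherwise apply Theorem~\ref{thm:local} to $uK_T$, with $d=\phi(u)-\phi(Mu)$ and $W_d=\sqrt dB_2^n$. By \eqref{eq:polar2}, $w(u/\sqrt d)\le20C_1u$, and so $\kappa(20C_1u)\le(20C_1)^2d$. In both cases, for a suitable $C_4$,
\[
 \kappa(C_4u)\le C\bigl(\phi(u)-\phi(Mu)\bigr).
\]
The function $\phi$ is nonnegative and nonincreasing. Integration against $du/u$ over $(r,\infty)$ therefore gives
\[
 \Phi(C_4r)\le C\int_r^{Mr}\phi(u)\frac{du}u\le C\phi(r).
\]
This holds for every $r>0$.

\emph{The right inequality.} Let $u<S(T)$ and $d=\max\{1,2\kappa(u)\}$. Then $w(u/\sqrt d)\le u$. By \eqref{eq:polar2}, Proposition~\ref{prop:converse} applies to $uK_T$. In view of \eqref{eq:kmin}, it gives
\[
 \phi(27u)-\phi(54u)\le C\kappa(u).
\]
For $u\ge S(T)$, Markov's inequality gives $\phi(27u)\le1$. Sum over those $u_j=2^jr/27$, $j\ge0$, that are less than $S(T)$. Since $u_0<S(T)$, \eqref{eq:kmin} absorbs the constant term, and
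\[
 \phi(r)\le1+C\sum_{j\ge0}\kappa(u_j)\le C\sum_{j\ge0}\int_{u_j/2}^{u_j}\kappa(u)\frac{du}u=C\,\Phi(r/54).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mm}]
The sets $T_{p,r}$ are symmetric, so the quoted theorems give $S(T_{p,r})\asymp\cM(T_{p,r})$. In the Gaussian case they give $S(T_{p,r})\asymp\gamma_2(T_{p,r})$. This settles Theorem~\ref{thm:quantile}.

For Theorem~\ref{thm:modulus}, let $\tilde w$ be nondecreasing with $a^{-1}w\le\tilde w\le aw$. Define $\tilde\kappa$ and $\tilde\Phi$ from $\tilde w$ by \eqref{eq:kappa}. If $w(r/\sqrt d)\le r$, then $\tilde w(ar/\sqrt{a^2d})\le ar$. Hence $\tilde\kappa(ar)\le a^2\kappa(r)$. Integrating, and then exchanging the roles of $w$ and $\tilde w$, we get
\begin{equation}\label{eq:stable}
 \tilde\Phi(ar)\le a^2\Phi(r),\qquad\Phi(ar)\le a^2\tilde\Phi(r).
\end{equation}
Only the constants in \eqref{eq:modulus} change.
\end{proof}

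\section{Consequences and an example}\label{sec:apps}

Unless stated otherwise, $X$ is now an arbitrary centered log-concave vector.

\subsection{Vectors without symmetry}

Up to a dilation, Anderson's inequality holds for every centered log-concave law.

\begin{corollary}\label{cor:anderson}
For every body $K$,
\[
 \mu(CK)\ge\min\Bigl\{\tfrac12,\ \sup_x\mu(x+K)\Bigr\}.
\]
\end{corollary}

\begin{proof}
We may assume $K\ne\R^n$. Take $T=K^\circ$ and let $\delta$ be the right side. By Theorem~\ref{thm:quantile} and \eqref{eq:anycenter}, $Q_\delta\le C\cG_\delta(T)\le C$.
\end{proof}

Let $\tilde\phi$ be the small ball exponent of $X-X'$. Since $\Prob(X-X'\in K)\le\sup_x\mu(x+K)$, Lemma~\ref{lem:swap} and Corollary~\ref{cor:anderson} give
\begin{equation}\label{eq:sym}
 \tilde\phi(2r)\le\phi(r)\le\max\{\log2,\tilde\phi(r/C)\}.
\end{equation}

\begin{corollary}\label{cor:nonsym}
Theorem~\ref{thm:modulus} holds whenever $X-X'$ is unconditional. In particular, it holds for independent centered coordinates with log-concave densities.
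\end{corollary}

\begin{proof}
The moduli of $X$ and $X-X'$ agree up to a universal factor. Apply the theorem to $X-X'$ and use \eqref{eq:stable} and \eqref{eq:sym}. The term $\log2$ is absorbed by \eqref{eq:kmin}, whose proof did not use unconditionality.
\end{proof}

\subsection{Metric entropy and quantization}

For polynomial rates, the covering numbers alone decide. Put
\[
 q(p)=Q_{e^{-p}},\qquad\eta(p)=\inf\{r>0:N(Z_p,rK_T)\le e^p\}.
\]
For a standard Gaussian vector, $Z_p$ is a ball of radius comparable to $\sqrt p$. The next statement is then the power case of the theorem of Kuelbs, Li and Linde \cite{KL,LL}.

\begin{corollary}
For every $\alpha>0$, the quantities $\sup_{p\ge1}p^\alpha q(p)$ and $\sup_{p\ge1}p^\alpha\eta(p)$ agree up to a factor that depends only on $\alpha$.
\end{corollary}

\begin{proof}
By \eqref{eq:sym} we may assume that $X$ is symmetric. If $p'=p/(1+C_0)\ge1$, then \eqref{eq:cover} gives $N(Z_{p'},32q(p')K_T)\le e^p$. Hence $\eta(p)\le Cq(p')$ by (F2). For smaller $p$, (F2) and (F3) give
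\[
 \eta(p)\le\sup_{t\in T}\rho_p(t)\le CS(T)\le Cq(1).
\]

Conversely, let $L\ge1$. Apply Proposition~\ref{prop:large} with $A=q(Lp)K_T$ and $d=Lp$. It shows that $8C_1(A+CLZ_p)$ has measure at least $7/8$. Lemma~\ref{lem:center} then yields
\[
 q(p)\le C_5\bigl(q(Lp)+L\eta(p)\bigr),
\]
with $C_5\ge1$. The first supremum is finite, since $\mu(rK_T)$ is at least a positive multiple of $r^n$ for small $r$. Choose $L^\alpha=2C_5$, multiply by $p^\alpha$, and take the supremum over $p$.
\end{proof}

The optimal error of quantization with $m$ points is
\[
 e_m=\inf_{|F|\le m}\E\min_{y\in F}\norm{X-y}_T.
\]
For Gaussian measures its order was related to small ball probabilities in \cite{DFMS,GLP}, under regularity assumptions on $\phi$.

\begin{corollary}
For every integer $m\ge2$, we have $e_m\asymp Q_{1/m}$.
\end{corollary}

\begin{proof}
Write $Q=Q_{1/m}$. Markov's inequality and Lemma~\ref{lem:center} give $Q\le Ce_m$.

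For the converse, consider the integers $j\ge1$ with $\delta_j=2^j/m\le1/2$. By (F3), $Q_{\delta_j}\le C2^jQ$. Theorem~\ref{thm:quantile} and \eqref{eq:B} provide a body $A_j$ and a set $F_j$ such that
\[
 \E\norm X_{A_j}\le1,\qquad|F_j|\le2^{-j}m,\qquad2^jA_j\subset F_j+C4^jQK_T.
\]
The set $F=\{0\}\cup\bigcup_jF_j$ has at most $m$ points. Put $\Delta=\min_{y\in F}\norm{X-y}_T$. The fourth moment bound in (F2) gives $\mu(2^jA_j)\ge1-C16^{-j}$, so
\[
 \Prob(\Delta>C4^jQ)\le C16^{-j}
\]
for these $j$. For all other $j\ge1$ we have $S(T)\le CQ_{3/4}\le CmQ\le C2^jQ$, and the same estimate follows from $\Delta\le\norm X_T$. Summing over $j$ gives $\E\Delta\le CQ$.
\end{proof}

\subsection{The coordinate basis}

We end with a case in which both sides of \eqref{eq:modulus} can be seen directly. Let the coordinates be independent and identically distributed, symmetric and of variance one. Put $G(u)=-\log\Prob(|X_1|>u)$ and $T=\{e_1,\dots,e_n\}$. Then
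\[
 \phi(r)=-n\log(1-e^{-G(r)}).
\]
Here $\widehat T=B_1^n$, and the usual estimates for order statistics give
\[
 w(k^{-1/2})\asymp G^{-1}(\log(en/k))\quad(1\le k\le n),\qquad
 w(\sigma)\asymp\sigma\sqrt n\quad(\sigma\le n^{-1/2}).
\]
The first range corresponds to $\kappa(r)$ of order $ne^{-G(r)}$, up to a constant change of $r$. This is the expected number of coordinates that exceed $r$. The second range gives $\kappa(r)\asymp n$ for small $r$, and its integral produces $n\log(1/r)$.

All points of $T$ have variance one, so the modulus on $T$ itself detects neither range. The passage to $\widehat T$ is therefore essential. The example also shows that changing $r$ by a constant factor can change $\phi(r)$ by an unbounded one. A formula built from quantities known only up to constants, such as $\cM$, must thus allow the dilations in \eqref{eq:modulus}.

\begin{thebibliography}{99}
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.
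\bibitem{Bed} W. Bednorz, \emph{Suprema of unconditional log-concave processes and the entropy of exponential tilts}, arXiv:2612.33733.
\bibitem{BL} W. Bednorz and R. Lata\l a, \emph{On the boundedness of Bernoulli processes}, Ann. of Math. 180 (2014).
\bibitem{BN} S. Bobkov and F. Nazarov, \emph{On convex bodies and log-concave probability measures with unconditional basis}, Lecture Notes in Math. 1807, Springer, 2003.
\bibitem{BGVV} S. Brazitikos, A. Giannopoulos, P. Valettas and B.-H. Vritsiou, \emph{Geometry of Isotropic Convex Bodies}, Amer. Math. Soc., 2014.
\bibitem{CEK} D. Cordero-Erausquin and B. Klartag, \emph{Moment measures}, J. Funct. Anal. 268 (2015).
\bibitem{DP} N. Dafnis and G. Paouris, \emph{Small ball probability estimates, $\psi_2$-behavior and the hyperplane conjecture}, J. Funct. Anal. 258 (2010).
\bibitem{DFMS} S. Dereich, F. Fehringer, A. Matoussi and M. Scheutzow, \emph{On the link between small ball probabilities and the quantization problem for Gaussian measures on Banach spaces}, J. Theoret. Probab. 16 (2003).
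\bibitem{GLP} S. Graf, H. Luschgy and G. Pag\`es, \emph{Functional quantization and small ball probabilities for Gaussian processes}, J. Theoret. Probab. 16 (2003).
\bibitem{Hit} P. Hitczenko, \emph{Domination inequality for martingale transforms of a Rademacher sequence}, Israel J. Math. 84 (1993).
\bibitem{HWW} X. Hu, H. Wang and X. Wu, \emph{Majorizing measures for canonical processes with log-concave tails}, arXiv:2609.13959.
\bibitem{Kol} A. Kolesnikov, \emph{Hessian metrics, $CD(K,N)$-spaces, and optimal transportation of log-concave measures}, Discrete Contin. Dyn. Syst. 34 (2014).
\bibitem{KL} J. Kuelbs and W. V. Li, \emph{Metric entropy and the small ball problem for Gaussian measures}, J. Funct. Anal. 116 (1993).
\bibitem{Lat} R. Lata\l a, \emph{On the equivalence between geometric and arithmetic means for log-concave measures}, in Convex Geometric Analysis, MSRI Publ. 34, 1999.
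\bibitem{LL} W. V. Li and W. Linde, \emph{Approximation, metric entropy and small ball estimates for Gaussian measures}, Ann. Probab. 27 (1999).
\bibitem{McC} R. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997).
\bibitem{MMP} S. Mendelson, E. Milman and G. Paouris, \emph{Generalized dual Sudakov minoration via dimension-reduction---a program}, Studia Math. 244 (2019).
\bibitem{Mil} E. Milman, \emph{Presenting a simple proof of the KLS theorem via the moment map}, arXiv:2612.30976.
\bibitem{Mou} J. Mourtada, \emph{Universal coding, intrinsic volumes, and metric complexity}, arXiv:2303.07279.
\bibitem{OT} I. Olkin and Y. L. Tong, \emph{Peakedness in multivariate distributions}, in Statistical Decision Theory and Related Topics IV, Springer, 1988.
\bibitem{Pao} G. Paouris, \emph{Small ball probability estimates for log-concave measures}, Trans. Amer. Math. Soc. 364 (2012).
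\bibitem{PTV} G. Paouris, K. Tikhomirov and P. Valettas, \emph{Hypercontractivity and lower deviation estimates in normed spaces}, Ann. Probab. 50 (2022).
\bibitem{SSZ} G. Schechtman, T. Schlumprecht and J. Zinn, \emph{On the Gaussian measure of the intersection}, Ann. Probab. 26 (1998).
\bibitem{Tal} M. Talagrand, \emph{Regularity of Gaussian processes}, Acta Math. 159 (1987).
\bibitem{CO} \emph{Weak domination and convex order for Rademacher series}, arXiv:2612.36381.
\bibitem{Zh} H. Zhang, \emph{Weak and strong moments of log-concave measures}, arXiv:2611.18867.
\end{thebibliography}
\end{document}
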